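\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn}{Notation}

\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\el}{\mathbf{e}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\defbold}{\textbf}

\begin{document}

\title{Finitely presented hereditarily just infinite groups that are not linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

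\begin{abstract}We construct finitely presented, residually finite, hereditarily just infinite groups that are not linear over any field.  They have property (T), contain every finite group and are not virtually residually soluble.  They are the elementary matrix groups over an explicit self-similar algebra, which is itself finitely presented, residually finite and just infinite.\end{abstract}

\section{Introduction}

\begin{notn}Groups are abstract groups unless they are called profinite.  We fix a finite field $F$, whose elements are called scalars, and `algebra' means associative $F$-algebra.  Rings and homomorphisms are unital, except where ideals or corners $eAe$ are involved.  We write $\EE_n(A)$ for the subgroup of $\GL_n(A)$ generated by the elementary matrices $\el_{kl}(r)$, and $\St_n(A)$ for the corresponding Steinberg group.
\end{notn}

An infinite group is \defbold{just infinite} if all its proper quotients are finite; the same term is used for rings.  A group is \defbold{hereditarily just infinite} if it is residually finite and all its subgroups of finite index are just infinite.  Every infinite finitely generated group has a just infinite quotient, and by work of Wilson and Grigorchuk (\cite{Wil71}, \cite{Gri}) the study of just infinite groups reduces to that of simple groups, branch groups and hereditarily just infinite groups.

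The classical members of the third class are $\mathbb{Z}$, the infinite dihedral group, and the centreless irreducible lattices of higher rank, which belong to it by the normal subgroup theorem of Margulis \cite{Mar}.  All of these are linear.  The class is now known to be much larger.  Wilson \cite{Wil10} built hereditarily just infinite profinite groups that are not virtually pro-$p$, and Reid \cite{Rei} showed that in the profinite case the property is characterized by conditions that can be arranged one step at a time along an inverse system.  Finitely generated nonlinear examples were found by Ershov and Jaikin-Zapirain \cite{EJ13}.  Kionke and Schesler \cite{KS}, again using an inverse system, found some that are not virtually residually-$p$ for any $p$, answering a question of Wilson.

These constructions spend infinitely many steps on controlling the normal subgroups, and so do not yield finite presentations.  In the other direction, there are finitely presented nonlinear groups that satisfy a normal subgroup theorem, such as the lattices of Burger and Mozes \cite{BM}, but none of them is known to be residually finite.  To our knowledge, every finitely presented hereditarily just infinite group found so far is virtually cyclic or commensurable with an arithmetic lattice (compare the list in \cite[\S 1]{KS}).  One might therefore suspect that finite presentation forces linearity.  We show that it does not.

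\begin{thm}\label{introthm}There is a finitely presented, hereditarily just infinite group $\Gamma$ that is not linear over any field.  It can be chosen with the following further properties:
\begin{enumerate}[(i)]
\item $\Gamma$ contains a copy of every finite group, and every finite-dimensional representation of $\Gamma$ over a field has finite image;
\item no subgroup of finite index in $\Gamma$ is residually soluble;
\item $\Gamma$ has Kazhdan's property (T).
\end{enumerate}
Such groups fall into infinitely many commensurability classes.\end{thm}

Part (ii) settles Wilson's question for finitely presented groups.  We take $\Gamma = \EE_n(R)$, where $n \ge 5$ is coprime to $|F|-1$ and $R$ is the algebra in the next result.

\begin{thm}\label{introring}There is a finitely presented algebra $R$ such that:
\begin{enumerate}[(i)]
\item $R$ is residually finite and just infinite, with profinite completion $F \times \prod_{j \ge 0}\Mat_{7\cdot 8^j}(F)$;
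\item $R$ has stable rank at most $2$;
\item $K_2(R)$ is finite.
\end{enumerate}\end{thm}

The algebra $R$ has finite codimension in the algebra of $8 \times 8$ matrices over itself.  The obvious presentation of such an algebra repeats a finite set of relations in smaller and smaller corners.  The main point of the construction is to choose the generators so that the defining relations occur among the \emph{entries} of the defining relations, which makes the repetitions redundant (Section~\ref{sec:fp}).  Parts (ii) and (iii) of Theorem~\ref{introring} are needed to pass from $R$ to $\EE_n(R)$.  They hold because the matrices of the generators are scalar outside a sparse set of simple shape (Section~\ref{sec:k}).

\begin{rem}Several ingredients have precedents.  Our $R$ is a branch algebra of the kind studied by Bartholdi \cite{Bar}, and its recursively defined generators are modelled on the directed automorphisms of branch groups (see \cite{Gri}).  Elementary groups over finitely generated subrings of products of matrix algebras appear in work of Kassabov and Nikolov \cite{KN}, and a Steinberg group was recently used in \cite{OAI} to obtain an infinite finitely presented residually finite torsion group.  The estimate for $K_2$ uses the idea of bounded control, as in Pedersen and Weibel \cite{PW}.\end{rem}

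\section{Preliminaries}

\begin{defn}A row $(r_1,\dots,r_k)$ over a ring $A$ is \defbold{unimodular} if $\sum_i r_iA = A$.  The ring has \defbold{stable rank at most $2$} if for each unimodular row $(r_1,r_2,r_3)$ there are $s_1,s_2 \in A$ such that $(r_1+r_3s_1,r_2+r_3s_2)$ is unimodular.\end{defn}

\begin{thm}\label{cited}Let $A$ be a ring and let $n \ge 5$.
\begin{enumerate}[(i)]
\item (\cite{KM}) If $A$ is finitely presented, then so is $\St_n(A)$.
\item (\cite{vdK}, \cite{ST}) If $A$ has stable rank at most $2$, then the kernel of $\St_n(A) \to \EE_n(A)$ is isomorphic to $K_2(A)$.
\item (\cite{EJ10}) If $A$ is finitely generated, then $\EE_n(A)$ has property (T).
\end{enumerate}\end{thm}

We use the following standard facts freely (see \cite{Wei}).  The functors $K_1$ and $K_2$ are Morita invariant, commute with finite products and direct limits, and take finite values on finite rings; also $K_2(F)=0$.  In particular $K_2$ vanishes on finite products of matrix algebras over $F$.  Quillen's resolution and additivity theorems \cite{Qui} will be used once.

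A possibly nonunital ring $J$ has \defbold{local units} if every finite subset lies in $eJe$ for some idempotent $e \in J$.  Then $K_i(J)$ is the direct limit of the groups $K_i(eJe)$.  Such a ring is idempotent and is flat over its unitization, so Suslin's excision theorem applies to it.

\begin{thm}[\cite{Sus}]\label{excision}Let $J$ be an ideal of a ring $A$, and suppose that $J$ and $A$ have local units.  Then there is a natural exact sequence
\[ K_2(J) \to K_2(A) \to K_2(A/J) \to K_1(J). \]\end{thm}

Finally we need a case of Munn's matrix rings with a sandwich multiplication \cite{Munn}.

\begin{defn}\label{munn}Let $M$ be an algebra with identity element $f$, containing idempotents $g,g'$ and an element $t \in g'Mg$.  Let $M^\sharp$ be obtained by adjoining an identity to the algebra of matrices
\[ \mu = \begin{pmatrix} m_1 & m_2 \\ m_3 & m_4 \end{pmatrix} \in \begin{pmatrix} M & Mg' \\ gM & gMg' \end{pmatrix}, \quad \text{with product} \quad \mu \circ \nu = \mu \begin{pmatrix} f & 0 \\ 0 & t \end{pmatrix} \nu. \]
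Suppose $M \subseteq fAf$ for an algebra $A$, and that $u \in (1-f)Ag$ and $u' \in g'A(1-f)$ satisfy $u'u=t$.  Then
\[ \lambda + \mu \mapsto \lambda + m_1 + m_2u' + um_3 + um_4u' \qquad (\lambda \in F) \]
is a homomorphism from $M^\sharp$ onto the subalgebra of $A$ generated by $M$, $u$ and $u'$.  We call it the \defbold{natural map}.\end{defn}

\section{A self-similar algebra}

Let $X = \{0,1,2,3,4,a,b,*\}$ and let $X_0 = \{a,b,*\}$.  Let $V$ be the vector space whose basis consists of the infinite words over $X$ in which all but finitely many letters are $*$.  Then $V = \bigoplus_{j \ge 0}V_j$, where $V_0$ is spanned by the constant word, and $V_j$ for $j \ge 1$ is spanned by the words whose last letter other than $*$ is in position $j$.  Thus $\dim V_j = 7 \cdot 8^{j-1}$ for $j \ge 1$.

Splitting off the first $j$ letters identifies $V$ with $F^{X^j} \otimes V$.  Each $r \in \End(V)$ is therefore a matrix
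\[ r = \sum_{v,w \in X^j} e_{vw} \otimes r_{vw}, \qquad r_{vw} \in \End(V), \]
where the $e_{vw}$ are matrix units.  We call the $r_{vw}$ the \defbold{entries of level $j$}; note that $(r_{vw})_{xy} = r_{vx,wy}$.  We abbreviate $e_{vw} \otimes 1$ to $e_{vw}$.  For $Y \subseteq X^j$, put $e_Y = \sum_{v \in Y}e_{vv}$, and write $\Mat_Y(A)$ for the matrices supported on $Y \times Y$ with entries in $A$.

Let $P = \prod_{j}\End(V_j) \subseteq \End(V)$, and let $\eps: P \to F$ be the action on $V_0$.  Since $F^X \otimes V_0 = V_0 \oplus V_1$ and $F^X \otimes V_j = V_{j+1}$ for $j \ge 1$, we have
\begin{equation}\label{eqP}
P = \{ r \in \Mat_X(P) \mid \eps(r_{x*}) = \eps(r_{*x}) = 0 \text{ for all } x \neq * \}, \qquad \eps(r) = \eps(r_{**}).
\end{equation}

\begin{defn}Put $f = 1-e_{**}$.  Let $k$ range over the nonnegative integers and $w$ over the basis words that do not begin with $*$.  Define elements of $P$ by
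\[ g: a^k0w \mapsto a^k0w, \quad g': b^k1w \mapsto b^k1w, \quad u: a^k0w \mapsto *^{k+1}w, \quad u': *^{k+1}w \mapsto b^k1w, \]
all other basis words being sent to zero, and put $t = u'u$.  Then $g$, $g'$ and $1-f$ are orthogonal idempotents, $u = (1-f)ug$ and $u' = g'u'(1-f)$.  So the span $Q$ of $1,f,g,g',u,u',t$ is an algebra.  Put $B = P \cap \Mat_X(Q)$.\end{defn}

We have $Q \subseteq B$, because
\begin{equation}\label{eqQ}
\begin{gathered}
g = e_{00} \otimes f + e_{aa} \otimes g, \qquad g' = e_{11} \otimes f + e_{bb} \otimes g', \qquad t = e_{10} \otimes f + e_{ba} \otimes t, \\
u = e_{*0} \otimes f + e_{*a} \otimes u, \qquad u' = e_{1*} \otimes f + e_{b*} \otimes u'.
\end{gathered}
\end{equation}
The purpose of $u$ and $u'$ is to generate the row and column indexed by $*$, through the identities
\begin{equation}\label{eqrow}
\begin{aligned}
e_{*x} \otimes (fr+us) &= u(e_{0x} \otimes r + e_{ax} \otimes s), \\
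e_{x*} \otimes (rf+su') &= (e_{x1} \otimes r + e_{xb} \otimes s)u'.
\end{aligned}
\end{equation}

\begin{defn}For $i \in \{1,2,3\}$ let $Y_i = \{1,2,3,4\} \setminus \{i\}$, and let
\[ Z_i = \Mat_{\{0,i\}}(F) \oplus \Mat_{Y_i}(Q) \oplus Fe_{X_0} \subseteq B. \]
Put $Z_4 = B$.  Given $\lambda \in F$ and $z_x \in Z_x$ for $x \in Y_i$, there is a unique $h \in \End(V)$ with
\begin{equation}\label{eqH}
h = e_{\{0,i\}} \otimes h + \sum_{x \in Y_i}e_{xx} \otimes z_x + \lambda e_{X_0},
\end{equation}
since every basis word has a first letter outside $\{0,i\}$.  These elements form a subalgebra $H_i \cong F \times \prod_{x \in Y_i}Z_x$ of $P$, and $\eps(h) = \lambda$.  We define $R$ to be the subalgebra of $P$ generated by the finite set
\[ \Sigma = B \cup H_1 \cup H_2 \cup H_3. \]
Put $\Sigma_0 = H_1 \cup H_2 \cup H_3$ and $\Sigma_i = H_i \cup Z_i$.  For $x \in \{0,1,2,3\}$, let $N_x$ be the algebra generated by $\Sigma_x$.  The elements of $N_0$ are diagonal at level $1$, so $\phi_x(h) = h_{xx}$ defines a homomorphism on $N_0$ for each $x \in X$.\end{defn}

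From now on, the indices $i$ and $l$ of these algebras range over $\{1,2,3\}$.

\begin{lem}\label{finlem}
\begin{enumerate}[(i)]
\item We have $N_i = \Mat_{\{0,i\}}(H_i) \oplus \Mat_{Y_i}(B) \oplus Fe_{X_0}$.
\item The map $\phi_0$ is the identity, $\phi_i(N_0) = N_i$, $\phi_4(N_0) = B$, and $\phi_x = \eps$ for $x \in X_0$.
\item We have $\bigcap_{x \neq 0}\ker\phi_x = 0$.  Hence $N_0,\dots,N_3$ are all finite.
\item The natural map $(fBf)^\sharp \to B$ is an isomorphism.
\end{enumerate}\end{lem}

\begin{proof}(i) The right-hand side contains $H_i$ and $Z_i$.  The reverse inclusion follows on multiplying elements of $H_i$ by the matrix units in $Z_i$, since $\phi_4(H_i) = B$.

(ii) This is immediate from (\ref{eqH}): we have $\phi_i(H_i) = H_i$, and $\phi_i(H_l) = Z_i$ for $l \neq i$.

(iii) An element $h$ of the intersection satisfies $h = e_{00} \otimes h$.  By iteration, it kills every word that contains a letter other than $0$, so $h=0$.

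(iv) Let $Q' = Q \cap \ker\eps$.  Then $Q' = fQ+uQ = Qf+Qu'$, and $Q' = Q'^2$ since $u=uf$.  As $fBf = \Mat_{X \setminus \{*\}}(Q)$, the image contains $e_{*x} \otimes Q'$ and $e_{x*} \otimes Q'$ for $x \neq *$ by (\ref{eqrow}), and hence $e_{**} \otimes Q'$.  So the map is onto by (\ref{eqP}).  Suppose $\lambda + m_1 + m_2u' + um_3 + um_4u' = 0$, with $m_1,\dots,m_4$ as in Definition~\ref{munn}.  Applying $\eps$ gives $\lambda = 0$.  Multiplying on each side by $f$ or $1-f$ shows that the other terms vanish separately.  Since $u$ is injective on $gV$ and $u'V = g'V$, we get $m_1 = \dots = m_4 = 0$.\end{proof}

Let $I = R \cap \ker\eps$, let $I_j = \Mat_{X^j}(I)$ and let $S_j = P \cap \Mat_{X^j}(F)$.

\begin{lem}\label{selfsim}We have $I = fR+uR = Rf+Ru' = IfI$.  For each $j \ge 0$ we have $R = P \cap \Mat_{X^j}(R) = S_j \oplus I_j$, and $R/I_j \cong S_j \cong \prod_{k \le j}\End(V_k)$.\end{lem}

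\begin{proof}Since $H_i \subseteq F + fRf$, Lemma~\ref{finlem}(iv) shows that the natural map $(fRf)^\sharp \to R$ is onto.  This gives the expressions for $I$.

The entries of elements of $\Sigma$ lie in $\Sigma$, so $R \subseteq \Mat_X(R)$.  For $h \in H_i$, the algebra $R$ contains $e_{00}h = e_{00} \otimes h$ and $e_{04}he_{40} = e_{00} \otimes \phi_4(h)$.  So it contains $e_{00} \otimes R$, and hence $\Mat_{X \setminus \{*\}}(R)$.  By (\ref{eqrow}) and $I = I^2$, it contains $\Mat_X(I)$.  Now (\ref{eqP}) gives $R = P \cap \Mat_X(R)$, and by induction $I_j \subseteq R = P \cap \Mat_{X^j}(R)$.  Thus $I_j$ is the kernel of the action of $R$ on $F^{X^j} \otimes V_0 = V_0 \oplus \dots \oplus V_j$, a space on which $S_j$ acts faithfully as $\prod_{k \le j}\End(V_k)$.\end{proof}

We now examine the entries of high level.

\begin{lem}\label{entrylem}
\begin{enumerate}[(i)]
\item Let $r \in \Sigma$.  A sequence of nonzero entries $r, r_{x_1y_1}, r_{x_1x_2,y_1y_2}, \dots$ changes value at most five times.
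\item Let $r \in \Sigma \setminus F$ and suppose $r_{xy} = r$ for some $x,y \in X$.  If $r \in B$, then $x,y \in X_0$; otherwise $x = y \notin X_0$.  Any two of $H_1,H_2,H_3,B$ intersect in $F$.
\item For each $r \in R$ there is a constant $c$ such that, at every level $j$, the matrix of $r$ has at most $c$ nonzero entries in each row and column, and at most $2^jc$ nonscalar entries in total.
\end{enumerate}\end{lem}

\begin{proof}Consider entries of level $1$.  An element $h$ of $H_i$ has entry $h$ in positions $(0,0)$ and $(i,i)$, and its other entries lie in $B$.  Elements of $B$ have entries in $Q$.  By (\ref{eqQ}), an element of $Q$ has entries in $F+Ff$ outside $X_0 \times X_0$, and each remaining entry lies in one of $F+Fg$, $F+Fg'$, $Fu$, $Fu'$, $Ft$.  An entry of an element $r$ of one of these five spaces is $r$ itself or lies in $F+Ff$.  Elements of $F+Ff$ have scalar entries.  This proves (i) and the first claim of (ii).  Since $h_{00} = h_{ii} = h$ for $h \in H_i$, it follows that $H_i \cap B = F$, and that $H_i \cap H_l \subseteq H_i \cap B$ for $l \neq i$.

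The property in (iii) is preserved by sums and products.  Iterating (\ref{eqQ}) gives, for example,
\[ u = \sum_{k<j}e_{*^{k+1},a^k0} \otimes f + e_{*^j,a^j} \otimes u. \]
From such formulae we see that an element of $Q$, and hence of $B$, has boundedly many nonzero entries in each row and column, and boundedly many nonscalar entries, at every level.  At level $j$, an element $h \in H_i$ is block diagonal, with $2^j$ entries equal to $h$ and fewer than $6 \cdot 2^j$ other blocks, each of which is the matrix of an element of $B$.  This proves (iii).\end{proof}

\begin{defn}Let $\Delta_j$ be the graph with vertex set $X^j$ that has an edge between $v$ and $w$, with \defbold{label} $r_{vw} \in \Sigma$, for each triple $(r,v,w)$ such that $r \in \Sigma$ and $r_{vw} \neq 0$.  The \defbold{$m$-ball} about $v$ is the subgraph induced on the vertices at distance at most $m$ from $v$.\end{defn}

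These graphs have uniformly bounded degree by Lemma~\ref{entrylem}(iii).  If $r$ is a linear combination of products of at most $m$ elements of $\Sigma$, then $r_{vw}$ is a linear combination of products of labels of the $m$-ball about $v$, and it vanishes unless $w$ lies in this ball.  The next lemma is used in the proofs of the just infinite property, the finite presentation and the finiteness of $K_2$.

\begin{lem}\label{locallem}For each $m$ there is an integer $\ell$ such that, whenever $j > \ell$, every $m$-ball $D$ in $\Delta_j$ satisfies at least one of the following:
\begin{enumerate}[(a)]
\item one of $H_1,H_2,H_3,B$ contains all the labels of $D$;
\item for some $x \in \{0,1,2,3\}$, all the vertices of $D$ lie in $X^\ell 0^{j-\ell-1}x$ and all its labels lie in $\Sigma_x$.
\end{enumerate}\end{lem}

\begin{proof}Let $E$ bound the number of edges in an $m$-ball, and put $\ell = 5E+1$.  Truncating words to length $k \le j$ maps $D$ onto a connected subgraph $D_k$ of $\Delta_k$.  If the labels of some $D_k$ all lie in $B$, then so do those of $D$, and (a) holds.  Assume that this does not happen.

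By Lemma~\ref{entrylem}(i) there is $k$ with $1 \le k \le \ell$ such that each edge of $D$ has the same label in $D_{k-1}$ as in $D_k$.  By Lemma~\ref{entrylem}(ii), and since scalars are diagonal, the two ends of an edge of $D_k$ either both have last letter in $X_0$ or both do not.  As $D_k$ is connected and has a label outside $B$, none of its vertices ends in $X_0$.  So none of its labels lies in $B \setminus F$; that is, they all lie in $\Sigma_0$.

Let $k' \in [k,j]$ be largest such that every vertex of $D$ has the letter $0$ in positions $k+1,\dots,k'$.  The labels of $D_{k'}$ still lie in $\Sigma_0$, so if $k'=j$ we have (b) with $x=0$.  Otherwise, since these labels are diagonal, all vertices of $D$ have the same letter $x \neq 0$ in position $k'+1$.  By our assumption $x = i \in \{1,2,3\}$, and the labels of $D_{k'+1}$ lie in $\Sigma_i$.  If $j = k'+1$ we have (b) with $x=i$.

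Suppose $j > k'+1$.  The elements of $\Sigma_i$ are block diagonal with respect to $\{0,i\}$ and its complement, with entries in $H_i$ on the first block and in $B$ on the second.  By connectedness and our assumption, the labels of $D_{k'+2}$ lie in $H_i$.  As $H_i \subseteq \Sigma_i$, we may repeat this step to obtain (a).\end{proof}

\begin{prop}\label{jiprop}Every nonzero element of $R$ has a nonzero scalar entry at some level.  Every nonzero ideal of $R$ contains some $I_j$.\end{prop}

\begin{proof}Let $r \neq 0$.  By Lemma~\ref{locallem}, each entry of $r$ of sufficiently high level lies in one of $B,N_0,\dots,N_3$.  Choose a nonzero one.  By Lemma~\ref{finlem}, a nonzero element of $N_0$ has a nonzero entry in some $N_i$ or in $B$; one of $N_i$ has a nonzero entry in $H_i$ or $B$; and one of $H_i$ has a nonzero entry in $B$.  So we reach a nonzero entry in $B$, and then one in $Q$.  An element of $Q$ is determined by its entries in the positions $(2,2)$, $(*,*)$, $(0,0)$, $(1,1)$, $(1,0)$, $(*,0)$ and $(1,*)$.  These lie in $F+Ff$, whose elements have scalar entries.  This proves the first claim.

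If $r_{vw} = \lambda \in F^\times$ at level $j$, then $(e_{v'v} \otimes s)r(e_{ww'} \otimes s') = \lambda e_{v'w'} \otimes ss'$ for all $v',w' \in X^j$ and $s,s' \in I$.  As $I = I^2$, the ideal generated by $r$ contains $I_j$.\end{proof}

Together with Lemma~\ref{selfsim}, this proves part (i) of Theorem~\ref{introring}.

\section{A finite presentation}\label{sec:fp}

Let $\tR$ be the algebra generated by copies of $B$, $H_1$, $H_2$ and $H_3$, subject only to the requirement that for each $x \in \{0,1,2,3\}$ the map $\Sigma_x \to \tR$ extends to a homomorphism on $N_x$.  Here $Z_i$ is always taken inside the copy of $B$.  All the algebras involved are finite, so $\tR$ is finitely presented.  Let $\pi: \tR \to R$ be the obvious surjection.

\begin{thm}\label{fpthm}The map $\pi$ is an isomorphism.\end{thm}

The algebra $\tR$ contains a copy of each of $B,N_0,\dots,N_3$, and $\pi$ is injective on each copy.  We keep the same names for them.  Some care is needed: for instance, we do not yet know that the copies of $e_{44} \otimes B$ in $N_1$, $N_2$ and $N_3$ coincide in $\tR$.

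There is a homomorphism $\psi: \tR \to \Mat_X(\tR)$ that sends each element of $\Sigma$ to its matrix of entries, regarded as elements of $\Sigma \subseteq \tR$.  Indeed, it is given on $B$ by the inclusion $B \subseteq \Mat_X(Q)$, on $N_i$ by the block decomposition in Lemma~\ref{finlem}(i), and on $N_0$ by the maps $\phi_x$, each of which has its image in one of $B,N_0,\dots,N_3$.  Iteration gives maps $\psi^j: \tR \to \Mat_{X^j}(\tR)$ with $\pi(\psi^j(r)_{vw}) = \pi(r)_{vw}$.

The key step is to show that the defining relations hold again in a corner of $\tR$.

\begin{lem}\label{cornerlem}There is a homomorphism $\sigma: \tR \to e_{00}\tR e_{00}$ such that $\sigma(q) = e_{00} \otimes q \in B$ for $q \in Q$, and $\sigma(h_{xx}) = e_{0x}he_{x0}$ for $h \in \Sigma_0$ and $x \in \{0,\dots,4\}$.\end{lem}

\begin{proof}Let $x \in \{0,\dots,4\}$.  For each $i$, the idempotent $e_{xx}$ lies in $Z_i$ and commutes with $H_i$ in $N_i$.  So it commutes with $N_0$ in $\tR$, and
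\[ \theta_x: N_0 \to e_{00}\tR e_{00}, \qquad \theta_x(h) = e_{0x}he_{x0} \]
is a homomorphism.  Define $\sigma_i: B \to e_{00}\tR e_{00}$ by $\sigma_i(z) = e_{04}(e_{44} \otimes z)e_{40}$, where $e_{44} \otimes z$ is taken in $N_i$.  This is a homomorphism, and $\sigma_i(q) = e_{00} \otimes q$ for $q \in Q$, since $e_{44} \otimes q \in Z_i$.  The relations of $N_i$ give
\begin{equation}\label{eqtheta}
\theta_i(h) = \theta_0(h), \qquad \theta_x(h) = \sigma_i(\phi_x(h)) \qquad (h \in H_i,\; x \in Y_i).
\end{equation}

We claim that $\theta_x$ factors through $\phi_x$ for each $x \in \{1,2,3,4\}$.  Choose distinct $i,l \in \{1,2,3\} \setminus \{x\}$.  Let $c_i \in H_i$ be given by (\ref{eqH}) with $z_x = 1$ and all other parameters zero, define $c_l \in H_l$ in the same way, and put $c = c_ic_l$.  By (\ref{eqtheta}) we have $\theta_x(c) = e_{00}$.  On the other hand, $\phi_y(c_i) = 0$ for $y \notin \{0,x,i\}$ and $\phi_y(c_l) = 0$ for $y \notin \{0,x,l\}$, so $\phi_y(c) = 0$ for $y \notin \{0,x\}$.  If $h \in \ker\phi_x$, then $ch = 0$ in $N_0$ by Lemma~\ref{finlem}(iii), and so $\theta_x(h) = \theta_x(ch) = 0$.  This proves the claim.

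Write $\theta_x = \rho_x\phi_x$, where $\rho_4$ is a homomorphism on $B$ and $\rho_i$ is a homomorphism on $N_i$.  As $\phi_4(H_i) = B$, (\ref{eqtheta}) shows that $\sigma_i = \rho_4$ for all $i$.  It then shows that $\rho_i$ agrees with $\theta_0$ on $H_i$, and with $\rho_4$ on $Z_i = \phi_i(H_l)$, where $l \neq i$.  By the definition of $\tR$, the maps $\theta_0,\rho_1,\dots,\rho_4$ have a common extension $\sigma$ to $\tR$.  It has the stated properties by (\ref{eqtheta}).\end{proof}

\begin{lem}\label{injlem}The map $\psi$ is injective.\end{lem}

\begin{proof}If $h \in H_i \cap \ker\eps$, then $h = \sum_{x=0}^4 e_{xx}he_{xx}$ in $N_i$, so $h \in f\tR f$.  Let $M$ be the subalgebra of $f\tR f$ generated by these elements and $fBf$.  Then $\psi(M) \subseteq \Mat_{X \setminus \{*\}}(\tR)$.  The formula $\mu \mapsto \sum_{x,y \neq *}e_{x0}\sigma(\mu_{xy})e_{0y}$ defines a homomorphism from the latter algebra to $f\tR f$.  By Lemma~\ref{cornerlem}, its composite with $\psi$ fixes the generators of $M$.  So $\psi$ is injective on $M$.

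The natural map $M^\sharp \to \tR$ is an isomorphism.  To see this, note that $N_0,\dots,N_3$ lie in $F \oplus M$, which is a subalgebra of $M^\sharp$, while $B \cong (fBf)^\sharp$ maps to $M^\sharp$ by Lemma~\ref{finlem}(iv).  The two maps agree on $Z_i \subseteq F \oplus fBf$, so they define a homomorphism $\tR \to M^\sharp$.  It is inverse to the natural map, as one checks on generators.  Thus each $r \in \tR$ is uniquely of the form
\begin{equation}\label{eqnormal}
r = \lambda + m_1 + m_2u' + um_3 + um_4u',
\end{equation}
with $\lambda \in F$, $m_1 \in M$, $m_2 \in Mg'$, $m_3 \in gM$ and $m_4 \in gMg'$.  Since $g\tR = gM + gMu'$, uniqueness shows that $us=0$ implies $gs = 0$ for $s \in \tR$.  Similarly $su' = 0$ implies $sg' = 0$.

Let $\mu \in \Mat_X(\tR)$ satisfy $\psi(u)\mu = 0$.  By (\ref{eqQ}), we have $f\mu_{0y} + u\mu_{ay} = 0$ for all $y$.  As $fu = 0$, both terms vanish.  Hence $g\mu_{ay} = 0$ as well, and so $\psi(g)\mu = 0$.  In the same way, $\mu\psi(u') = 0$ implies $\mu\psi(g') = 0$.

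Now let $r \in \ker\psi$ be written as in (\ref{eqnormal}).  Then $\pi(r) = 0$, so $\lambda = \eps(\pi(r)) = 0$.  Multiplying on each side by $f$ or $1-f$, we see that the other four terms lie in $\ker\psi$.  By the previous paragraph, so do $m_1,\dots,m_4$.  Hence $r=0$.\end{proof}

\begin{proof}[Proof of Theorem~\ref{fpthm}]Let $r \in \ker\pi$ be a linear combination of products of at most $m$ elements of $\Sigma$.  Each entry of $\psi^j(r)$ is a linear combination of products, computed in $\tR$, of labels of a single $m$-ball in $\Delta_j$.  For large $j$, Lemma~\ref{locallem} places each such entry in one of $B,N_0,\dots,N_3$.  The entries lie in $\ker\pi$, and $\pi$ is injective on these five algebras, so $\psi^j(r) = 0$.  By Lemma~\ref{injlem}, $r=0$.\end{proof}

\section{Stable rank and control over $K_2$}\label{sec:k}

\begin{prop}\label{srprop}The algebra $R$ has stable rank at most $2$.\end{prop}

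\begin{proof}Let $(r_1,r_2,r_3)$ be unimodular.  By Lemma~\ref{entrylem}(iii), we can choose a level $j$ at which the total number $k$ of nonscalar entries of $r_1,r_2,r_3$ satisfies $3k \le 8^j$.  Let $\bar{r}_i \in S_j$ be obtained by applying $\eps$ to the entries of $r_i$, so that $r_i - \bar{r}_i \in I_j$.  Since $S_j$ is semisimple, there are $s_1,s_2 \in S_j$ and $\gamma \in \GL_2(S_j)$ with $(\bar{r}_1+\bar{r}_3s_1,\bar{r}_2+\bar{r}_3s_2)\gamma = (1,0)$.  Then
\[ (r_1+r_3s_1,r_2+r_3s_2)\gamma = (1+z_1,z_2), \quad \text{where } z_1,z_2 \in \sum_i (r_i-\bar{r}_i)S_j. \]
It is enough to find $s \in R$ such that $(1+z_1,z_2+r_3s)$ is unimodular.  Write $1 = (1+z_1)c_1 + z_2c_2 + r_3c_3$ with $c_1,c_2,c_3 \in R$.

The matrix $z_1$ has at most $k$ nonzero rows, and each of its entries lies in $I = f(fR)+u(fR)$.  Hence $z_1 = \alpha\beta$ for matrices $\alpha,\beta$ over $I$ of sizes $8^j \times 2k$ and $2k \times 8^j$.  The scalar columns killed by $z_2$ form a subspace of codimension at most $k$.  So there are scalar matrices $\xi,\eta$, of the same sizes as $\alpha,\beta$, with $z_2\xi = 0$ and $\eta\xi = 1$.  Put
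\[ s = c_3\alpha\eta, \qquad d = (1-\xi\eta)c_2z_1 + \xi\beta. \]
Both lie in $I_j \subseteq R$, and
\[ (z_2+r_3s)d = z_2c_2z_1 + r_3c_3z_1 = z_1 - (1+z_1)c_1z_1. \]
The right ideal generated by $1+z_1$ and $z_2+r_3s$ therefore contains $z_1$, and hence $1$.\end{proof}

Let $\tau: K_2(R) \to K_2(\Mat_X(R)) = K_2(R)$ be induced by the inclusion $R \subseteq \Mat_X(R)$.  The inclusion $R \subseteq \Mat_{X^j}(R)$ then induces $\tau^j$.

\begin{lem}\label{taulem}The map $\tau$ is injective.\end{lem}

\begin{proof}As $u$ is injective on $gV$, we have $I = fR \oplus uR \cong fR \oplus gR$ as right modules.  So $I_1$ is isomorphic to the direct sum of the right ideals $e\Mat_X(R)$, where $e$ runs through the idempotents $e_{xx} \otimes f$ and $e_{xx} \otimes g$.  These idempotents lie in $I_1$, so $e\Mat_X(R) = eI_1 = eR$.  Thus $I_1$ is a finitely generated projective right $R$-module.

For a finitely generated projective right $R$-module $L$, consider
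\[ 0 \to L \otimes_R I_1 \to L \to L/LI_1 \to 0. \]
This is an exact sequence of exact functors of $L$, with values in the modules that have a finite resolution by finitely generated projectives.  By the resolution theorem, that category has the same $K$-groups as $R$.  By the additivity theorem, the maps induced on $K_2(R)$ by the outer functors add up to the identity.

The first functor is $L \mapsto (L \otimes_R \Mat_X(R)) \otimes_{\Mat_X(R)} I_1$, so the map it induces factors through $\tau$.  The last factors through the category of finite $R/I_1$-modules.  These all have finite resolutions, being direct sums of the modules $eR/eI_1$ for $e \in \{e_{00},e_{**}\}$.  As $K_2(R/I_1) = 0$, the last functor induces zero.  So the identity of $K_2(R)$ factors through $\tau$.\end{proof}

\begin{thm}\label{k2thm}The group $K_2(R)$ is finite.\end{thm}

\begin{proof}Write $C_1,C_2,C_3,C_4$ for $H_1,H_2,H_3,B$, and let $o_x = 0^{j-1}x \in X^j$ for $x \in \{0,1,2,3\}$.  Let $L(v,m)$ be the algebra generated by the labels of the $m$-ball about $v$.  We begin with two consequences of Lemma~\ref{locallem}, which hold for fixed $m$ and all large $j$.
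\begin{enumerate}[(1)]
\item If no $C_k$ contains $L(v,m)$, then $v$ is at distance at most $m'$ from some $o_x$, where $m'$ depends only on $m$.
\item All vertices of the $m$-ball about $o_x$ end in $x$, and $L(o_x,m) = N_x$.
\end{enumerate}
For (1), we have $v = w0^{j-\ell-1}x$ with $w \in X^\ell$.  The element $e_{w,0^\ell} \otimes f$ of $R$ has entry $1$ in position $(v,o_x)$, and there are only finitely many such elements to express in terms of $\Sigma$.  For (2), every nonzero element of $\Sigma_x$ labels a loop at $o_x$.  So case (a) of the lemma fails, and case (b) holds for this $x$.

Fix a nonprincipal ultrafilter on the set of levels $j$, and let $\mc{M}$ be the ultraproduct of the algebras $\Mat_{X^j}(R)$.  Conditions on a representing sequence $(r_j)$ are to hold for almost all $j$.  Let $\mc{A} \subseteq \mc{M}$ consist of the sequences for which there is an $m$ such that each entry $(r_j)_{vw}$ lies in $L(v,m)$, and vanishes unless $w$ is within distance $m$ of $v$.  This is a subalgebra, and it contains every sequence of diagonal matrices with entries $0$ and $1$.

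Given a sequence of subsets $W_j \subseteq X^j$, the elements of $\mc{A}$ whose nonzero rows are at bounded distance from $W_j$ form an ideal.  It has local units, namely the diagonal idempotents of the $m$-neighbourhoods of the $W_j$.  Let $J_0$ be the ideal obtained from $W_j = \{o_0,\dots,o_3\}$.  For $1 \le k \le 4$, let $J_k$ be obtained from the set of ends of edges labelled in $C_k \setminus F$, and let $D_k$ be the subring of those elements of $J_k$ whose entries all lie in $C_k$.  Put $J = J_0 + J_1 + \dots + J_4$.

We claim that the images of $K_2(D_1),\dots,K_2(D_4)$ generate a subgroup of finite index in $K_2(J)$.  Let $r \in J_k$ with $k \ge 1$.  For a suitable $m$, each nonzero row $v$ of $r$ has its entries in $L(v,m)$, and $L(v,m)$ meets $C_k \setminus F$.  Distinct $C_k$ intersect in $F$.  So by (1), either $L(v,m) \subseteq C_k$, or $v$ is at bounded distance from some $o_x$.  Hence $J_k \subseteq D_k + J_0$.  For the same reason, $J_k \cap J_{k'} \subseteq J_0$ for $k \neq k'$.  As these ideals have local units, it follows that
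\[ J/J_0 = \prod_{k=1}^4 D_k/(D_k \cap J_0). \]
The $m$-balls about the $o_x$ have bounded size, and an ultrapower of a finite ring is that ring.  So by (2), $J_0$ is an increasing union of corners of the form $\prod_{x=0}^3\Mat_{n_x}(N_x)$, and $K_2(J_0) = \prod_x K_2(N_x)$ is finite.  Similarly $D_k \cap J_0$ is an increasing union of corners $\prod_x \Mat_{n_x}(C_k \cap N_x)$, with $x$ running over a fixed subset of $\{0,1,2,3\}$, so $K_1(D_k \cap J_0)$ is finite.  By Theorem~\ref{excision}, the map $K_2(J) \to K_2(J/J_0)$ has finite kernel, and $\prod_k K_2(D_k) \to K_2(J/J_0)$ has finite cokernel.  This proves the claim.

Reading a word in the Steinberg generators one level at a time gives a homomorphism $\kappa$ from $K_2(\mc{M})$ to the ultraproduct of the groups $K_2(\Mat_{X^j}(R))$, that is, to the ultrapower of $K_2(R)$.  On $K_2(D_k)$ it factors through the ultrapower of the finite group $K_2(C_k)$.  By the claim, the image $\Phi$ of $K_2(J)$ under $\kappa$ is finite.

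Let $\delta: R \to \mc{A}$ send $r$ to the sequence of its matrices, and let $\delta'$ be $\delta$ followed by $\eps$ on each entry.  These homomorphisms agree modulo $J$, since they do so on $\Sigma$.  For $\zeta \in K_2(R)$, Theorem~\ref{excision} now shows that $\delta_*\zeta - \delta'_*\zeta$ comes from $K_2(J)$.  We have $\kappa(\delta'_*\zeta) = 0$, since $K_2(F) = 0$.  Hence $\kappa(\delta_*\zeta)$, which is the class of the sequence $(\tau^j\zeta)$, lies in $\Phi$.  By Lemma~\ref{taulem}, this embeds $K_2(R)$ in $\Phi$.\end{proof}

Theorem~\ref{fpthm}, Proposition~\ref{srprop} and Theorem~\ref{k2thm} complete the proof of Theorem~\ref{introring}.

\section{The hereditarily just infinite property}

Let $n \ge 5$ be coprime to $|F|-1$, and let $\Gamma = \EE_n(R)$.  Let $\Gamma_j$ be the subgroup generated by the matrices $\el_{kl}(r)$ with $r \in I_j$.

\begin{lem}\label{csplem}The groups $\Gamma_j$ are perfect and normal in $\Gamma$, and they have trivial intersection.  We have $\Gamma/\Gamma_j \cong \prod_{k \le j}\SL(V_k^{\oplus n})$, and every subgroup of finite index in $\Gamma$ contains some $\Gamma_j$.\end{lem}

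\begin{proof}Since $I_j = I_j^2$, each generator $\el_{kl}(r)$ of $\Gamma_j$ is a product of commutators $[\el_{km}(s),\el_{ml}(s')]$ with $s,s' \in I_j$ and $m \neq k,l$.  So $\Gamma_j$ is perfect, and it is still generated if the generators in any one position are omitted.  By the Steinberg relations, conjugation by $\el_{lk}(r')$ with $r' \in R$ sends the generators in positions other than $(k,l)$ into $\Gamma_j$.  So $\Gamma_j$ is normal.

There are surjections $\St_n(R/I_j) \to \Gamma/\Gamma_j \to \EE_n(R/I_j)$.  Their composite is injective by Theorem~\ref{cited}(ii), since $R/I_j$ is a product of matrix algebras over $F$.  This identifies $\Gamma/\Gamma_j$.  Also $\bigcap_j\Gamma_j = 1$, because $\bigcap_j I_j = 0$.

Let $\Lambda \unlhd \Gamma$ have finite index.  The set of $r \in R$ such that $\el_{kl}(r) \in \Lambda$ for all $k \neq l$ is an additive subgroup of finite index, and it is an ideal by the commutator relations.  By Proposition~\ref{jiprop} it contains some $I_j$.\end{proof}

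\begin{prop}\label{hjiprop}Let $N$ be a nontrivial subgroup of $\Gamma$ whose normalizer has finite index.  Then $N$ contains some $\Gamma_j$.\end{prop}

\begin{proof}Let $1 \neq \gamma \in N$.  We regard $\gamma$ at level $j$ as a matrix of size $8^jn$ over $R$, and call a row or column scalar if all its entries are scalars.  Note that $\gamma \notin F \cdot 1$, since $\eps(\gamma) \in \SL_n(F)$ and $n$ is coprime to $|F|-1$.

At some level there are a scalar column $\xi$ and a scalar row $\eta$ with $\eta\xi = 0$ and $\eta\gamma\xi \neq 0$.  Otherwise $\gamma$ would be diagonal with equal diagonal entries at every level, and Proposition~\ref{jiprop} would give $\gamma \in F \cdot 1$.  By the same proposition, $\eta\gamma\xi$ has a nonzero scalar entry, say in position $(v,w)$.  Tensoring $\xi$ with the coordinate column of $w$, and $\eta$ with the coordinate row of $v$, we may assume that
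\[ \eta\xi = 0, \qquad \eta\gamma\xi \in F^\times. \]
These conditions persist if we tensor $\xi$ and $\eta$ with the coordinate vectors of one and the same word.  By Lemma~\ref{entrylem}(iii), for most long words the resulting column $\gamma\xi$ is scalar.  We may thus work at a level $j$ such that $\gamma\xi$ is scalar, $\Gamma_j$ normalizes $N$, and $\gamma\inv$ has at least two scalar rows.  The column $\gamma\xi$ is not proportional to $\xi$.  Combining two coordinate rows, we find a scalar row $\eta' \neq 0$ such that $\eta'\xi = 0$ and $\eta'\gamma\inv$ is scalar.

Let $d = 8^jn$.  The group $\Gamma_j$ contains every elementary $d \times d$ matrix whose off-diagonal entry lies in $I$.  This holds by definition for positions outside the $n$ diagonal blocks, and follows for the others by taking commutators, as $I = I^2$.  In particular, $\Gamma_j$ contains
\[ T = \{1 + (s-1)f \mid s \in \SL_d(F)\} \cong \SL_d(F). \]
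The elements $\alpha = 1 + \xi\eta'f$ and $\gamma\alpha\gamma\inv = 1 + (\gamma\xi)(\eta'\gamma\inv)f$ correspond to distinct transvections in $\SL_d(F)$.  So $\gamma\alpha\gamma\inv\alpha\inv$ is a nontrivial element of $N \cap T$.  It is not central in $T$, since the corresponding element of $\SL_d(F)$ fixes a nonzero vector.  As $N \cap T \unlhd T$, we conclude that $T \le N$.

Thus $N$ contains all the elementary $d \times d$ matrices with off-diagonal entry $f$.  Taking commutators with $\Gamma_j$, it contains those with off-diagonal entry in $IfI = I$.  Hence $\Gamma_j \le N$.\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm}]Since $F$ is finite, $R$ is finitely presented as a ring.  By Theorems~\ref{introring} and \ref{cited}, the group $\Gamma$ is the quotient of the finitely presented group $\St_n(R)$ by a finite subgroup.  So it is finitely presented.  It is infinite and residually finite by Lemma~\ref{csplem}, and hence hereditarily just infinite by Proposition~\ref{hjiprop}.  Property (ii) follows from Lemma~\ref{csplem}, and (iii) from Theorem~\ref{cited}(iii).

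The last proof shows that $\Gamma$ contains $\SL_d(F)$ for arbitrarily large $d$, so it contains every finite group.  In particular it contains elementary abelian $p$-groups of unbounded rank for every prime $p$, and so has no faithful finite-dimensional representation over any field.  Since $\Gamma$ is just infinite, (i) follows.

Finally, by Lemma~\ref{csplem} the profinite completion of $\Gamma$ is
\[ \widehat{\Gamma} = \SL_n(F) \times \prod_{j \ge 0}\SL_{7 \cdot 8^jn}(F). \]
The composition factors of an open subgroup of $\widehat{\Gamma}$ determine $|F|$, so different fields give incommensurable groups.\end{proof}

\begin{rem}The group $\widehat{\Gamma}$ is a Cartesian product of finite groups, so it has no just infinite profinite quotient.  The hereditarily just infinite property of $\Gamma$ is therefore not detected by the inverse system criteria of \cite{Rei}.  In this respect $\Gamma$ differs from the groups of \cite{KS}, whose completions are hereditarily just infinite.  We do not know whether a finitely presented group and its profinite completion can both be hereditarily just infinite.\end{rem}

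\end{document}
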